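\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title[A complex $6$-sphere of positive entropy]{A complex $6$-sphere with automorphisms\\ of positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Complex structure on the six-sphere, topological entropy, K3 surface, non-K\"ahler threefold}
\subjclass[2020]{32J17, 32M05, 37F80, 14J28}

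\begin{document}

\begin{abstract}
We construct a complex structure on $S^6$ with a holomorphic $\C^*$-action of positive topological entropy, and we do the same for $S^3\times S^3$ and $S^1\times S^5$. All three threefolds come from one automorphism of a K3 surface, and they have no non-constant meromorphic functions.
\end{abstract}

\maketitle

\section{Introduction}

By theorems of Gromov \cite{Gr03} and Yomdin \cite{Yo87}, the topological entropy of an automorphism of a compact K\"ahler manifold is the logarithm of its spectral radius on cohomology. In particular, holomorphic flows on such a manifold have zero entropy. The same is true on every compact complex surface, by a result of Cantat \cite{Ca99}. It fails in dimension three, as the diagonal subgroup acting on a compact quotient $\Gamma\backslash SL_2(\C)$ shows \cite{Gh95}. There the entropy comes from the geodesic flow of a hyperbolic $3$-manifold, whose fundamental group is very large.

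The manifold with the least topology is the sphere. Complex structures on $S^6$ were found in 2026; see \cite{LR26, Vi26} for constructions and for references to the original work. The constructions known to us start from threefolds fibred by complex tori over the projective line, and they give algebraic dimension one.

This leads to the question whether an automorphism of a complex $6$-sphere can have positive entropy. The question also makes sense for the manifolds $S^1\times S^5$ and $S^3\times S^3$, which underlie the threefolds of Hopf and of Calabi and Eckmann \cite{CE53}. We answer it for all three, using the following terminology.

\begin{definition}
A holomorphic action of $\C^*$ on a compact complex manifold has \emph{positive entropy} if the number $e\in\C^*$ acts with positive topological entropy.
\end{definition}

\begin{mainthm}
Each of the manifolds $S^6$, $S^3\times S^3$ and $S^1\times S^5$ has a complex structure with a holomorphic $\C^*$-action of positive entropy. Moreover, every meromorphic function on these three complex manifolds is constant.
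\end{mainthm}

We know of no earlier automorphism of positive entropy for a complex structure on any of these manifolds. The proof does not use the earlier work on $S^6$, so it also gives an independent construction of a complex $6$-sphere.

We start from a projective K3 surface $S$ with an automorphism $f$ such that $1-f^*$ is invertible on $H^2(S;\Z)$. This condition has two consequences. First, the mapping torus of $f$ has the homology of $S^1\times S^4$. Second, every smooth curve $C\subset S$ is the divisor of a section of $f^*L\otimes L^{-1}$ for some line bundle $L$. With this section we suspend $f$ to a compact threefold $X_0$ with a $\C^*$-action whose fixed locus is $C$.

A fixed point of $f$ outside $C$ gives an elliptic curve in $X_0$. We replace that curve by a Hopf surface, and obtain a threefold $X$ for which $X/S^1$ is a homotopy $5$-sphere. Then $X$ is $S^6$, $S^3\times S^3$ or $S^1\times S^5$ according as $C$ is rational, elliptic or empty.

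\begin{remark}
The entropy of $e^r$ is $|r|$ times that of $e$, which is finite. So every positive number is the entropy of an automorphism of $X$. By \cite{Ca99}, the theorem has no analogue for $S^1\times S^3$.
\end{remark}

Fine and Panov \cite{FP10} obtained simply connected threefolds with $\C^*$-actions by resolving orbifold quotients of $SL_2(\C)$. Those actions again come from geodesic flows, and the threefolds have $b_2>0$.

Several of our ingredients have precedents. The K3 surface is built by the method of twisting and gluing lattices due to McMullen \cite{Mc16}, who already realized the same Salem number on a projective K3 surface. The use of a large twist to preserve the ample cone appears in \cite{Br20}. The threefold $X_0$ is a twisted form of Kodaira's model of a nodal elliptic fibre \cite{Ko63}. On the orbit space, our surgery is the one that Cappell and Shaneson \cite{CS76} apply to torus bundles.

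Replacing an elliptic curve by a Hopf surface is a form of Kodaira's logarithmic transformation, which Tsuji \cite{Ts84} used on Hopf threefolds. In our case $f$ is resonant at each fixed point, and we cannot assume that it is linearizable there. Lemma \ref{key} performs the surgery without any linearization.

Section \ref{k3} constructs the pair $(S,f)$. Section \ref{susp} introduces $X_0$ and describes its orbit space and its dynamics. Section \ref{last} contains the surgery and the proof of the Main Theorem.

\section{The K3 surface $S$}\label{k3}

We use standard facts on K3 surfaces from \cite{Hu16} and on discriminant forms from \cite{Ni80}. A \emph{root} is a lattice vector of square $-2$. Put
$$P(x)=x^4-x^3-x^2-x+1,\qquad \Phi(x)=x^{18}-x^9+1 .$$
Both polynomials are irreducible, and $\Phi$ is the $54$th cyclotomic polynomial. The zeros of $P$ are $\lambda=1.722\ldots$, its inverse, and two numbers of modulus one. We have $P(1)=-1$, $\Phi(1)=1$ and $P(-1)=\Phi(-1)=3$.

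\begin{proposition}\label{surface}
There is a projective K3 surface $S$ with an automorphism $f$ such that:
\begin{enumerate}
\item the characteristic polynomial of $f^*$ is $P\Phi$ on $H^2(S;\Z)$ and $P$ on $\Pic S$;
\item $S$ has an elliptic fibration, and contains two disjoint smooth rational curves.
\end{enumerate}
\end{proposition}

We first construct the Picard lattice and the transcendental lattice. Let $F$ be $P$ or $\Phi$, and write $F(x)=x^dR(x+x^{-1})$. Put $\mathcal O=\Z[x]/(F)$ and $y=x+x^{-1}\in\mathcal O$, and let a bar denote the involution $x\mapsto x^{-1}$. For $0\ne\alpha\in\Z[y]$, consider the form
$$(m,n)=\Tr_{\Q(x)/\Q}\bigl(\alpha\, m\bar n/R'(y)\bigr)$$
on $\mathcal O$. By Euler's formula, $(m,m)$ is twice the coefficient of $y^{d-1}$ in $\alpha m\bar m$. So $\mathcal O$ is an even lattice, and multiplication by $x$ is an isometry.

Since $F'(x)=x^{d-1}(x-x^{-1})R'(y)$ and $x-1$ is a unit, the discriminant group is isomorphic to $\mathcal O/\alpha(x+1)\mathcal O$. The space $\mathcal O\otimes\R$ is an orthogonal sum of planes, one for each zero of $R$. A zero larger than $2$ gives a hyperbolic plane. A zero in $(-2,2)$ gives a definite plane, whose sign is that of $\alpha/R'(y)$ at this zero.

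For $F=P$ we have $R(y)=y^2-y-3$, with zeros $y_1=2.30\ldots$ and $y_2=-1.30\ldots$, and $R(-7)=53$. For $F=\Phi$ we have $R(y)=D(D(y))-1$, where $D(y)=y^3-3y$. Modulo $53$ we find $D(-7)\equiv-4$ and $D(-4)\equiv1$. In both cases, then, $\mathfrak p=(53,y+7)$ is an ideal of $\Z[y]$ with quotient $\F_{53}$. We take $\alpha$ to be a generator of $\mathfrak p$, as follows.

For $F=P$, take $\alpha=y+7$. This gives a lattice $N$ of signature $(1,3)$.

For $F=\Phi$, the field $\Q(x)$ is the $27$th cyclotomic field, which has class number one \cite[Theorem 11.1]{Wa97}. Hence the narrow Hilbert class field of $\Q(y)$ lies in $\Q(x)$. As $\Q(x)/\Q(y)$ is ramified above $3$, the field $\Q(y)$ has narrow class number one. So $\mathfrak p$ has a generator with any prescribed signs. We choose $\alpha$ so that $\alpha/R'(y)$ is positive at exactly one of the nine zeros of $R$. This gives a lattice $T$ of signature $(2,16)$.

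\begin{lemma}\label{glue}
The sum $N\oplus T$ has an even unimodular overlattice $\Lambda$, in which $N$ and $T$ are primitive, and to which multiplication by $x$ extends. Moreover, $N$ is isometric to $U\oplus A_2(-53)$, where $U$ is the even unimodular lattice of signature $(1,1)$.
\end{lemma}

\begin{proof}
Both discriminant groups are isomorphic, as $\Z[x]$-modules, to
$$\Z/3\ \oplus\ \F_{53}[x]/(x^2+7x+1),$$
where $x$ acts by $-1$ on $\Z/3$. The second summand is the field $\F_{53^2}$, because $45$ is not a square modulo $53$.

A non-degenerate $x$-invariant quadratic form on this field is a multiple of the norm. Since the norm is onto $\F_{53}$, any two such forms are equivariantly isometric, and they are anisotropic. In particular, the $53$-parts for $N$ and $T$ are equivariantly anti-isometric.

The group $\Z/3$ carries two non-degenerate forms. They are opposite to each other and have signatures $\pm2$ modulo $8$. The signatures $-2$ and $-14$ of $N$ and $T$ add up to zero modulo $8$. By Milgram's formula, the $3$-parts are therefore opposite as well. Gluing along the resulting equivariant anti-isometry gives $\Lambda$ \cite[Section 1.6]{Ni80}.

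The discriminant group of $U\oplus A_2(-53)$ is $\Z/3\oplus(\Z/53)^2$, and its $53$-part is anisotropic because $53\equiv2 \pmod 3$. This lattice has the same signature as $N$, so Milgram's formula shows that the two discriminant forms agree. The lattices are indefinite of rank $4$, and their discriminant groups have two generators. They are isometric by \cite[Corollary 1.13.3]{Ni80}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{surface}]
Write $N\otimes\R=\Pi_1\oplus\Pi_2$, where $\Pi_i$ is the plane belonging to $y_i$. On the hyperbolic plane $\Pi_1$, the eigenvalues of $x$ are $\lambda^{\pm1}$. So $x$ preserves each component of the cone of positive vectors of $\Pi_1$.

We claim that no root $r\in N$ is orthogonal to a positive vector of $\Pi_1$. We have $\alpha r\bar r=k-y$ for some $k\in\Z$, and $k\equiv-7\pmod{53}$ because $\alpha=y+7$ divides $k-y$. The components of $r$ in $\Pi_1$ and $\Pi_2$ have squares
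$$2(k-y_1)/\sqrt{13}\quad\text{and}\quad -2(k-y_2)/\sqrt{13}.$$
The second square is non-positive. If $r$ were orthogonal to a positive vector of $\Pi_1$, the first would be non-positive too. Then $-1\le k\le2$, which contradicts the congruence. This proves the claim, and it follows that $x$ preserves a Weyl chamber of $N$.

Let $\omega$ be an eigenvector of $x$ in the complexification of the positive plane of $T\otimes\R$. Then $(\omega,\omega)=0$ and $(\omega,\bar\omega)>0$. Since $\Phi$ is irreducible, $\omega^\perp\cap\Lambda=N$. The lattice $\Lambda$ has signature $(3,19)$, so by the surjectivity of the period map there is a marked K3 surface $S$ with period $\C\omega$. It is projective, with $\Pic S=N$.

After changing the marking by reflections and a sign, we may assume that the invariant chamber is the ample cone. The Torelli theorem then gives an automorphism $f$ with $f^*=x$. This proves (1).

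By Lemma \ref{glue}, $\Pic S$ contains a non-zero isotropic vector, so $S$ has an elliptic fibration. Let $e,e'$ be the standard basis of $U$. Since $109=5^2+5\cdot7+7^2$, there is a vector $n\in A_2(-53)$ of square $-106\cdot109$. As $76^2+1=53\cdot109$, the vectors
$$r_1=e-e',\qquad r_2=76(e+e')+n$$
are orthogonal roots. The only roots in their rational span are $\pm r_1$ and $\pm r_2$.

Choose a class of positive square which is orthogonal to $r_1$ and $r_2$, and to no root outside their span. Using reflections and a sign, we may assume that it is nef and that $r_1$ and $r_2$ are effective. By the Hodge index theorem, the irreducible components of $r_1$ and $r_2$ are $(-2)$-curves orthogonal to this class. So $r_1$ and $r_2$ are themselves the classes of smooth rational curves, and these are disjoint.
\end{proof}

We record four consequences of (1).
\begin{itemize}
\item The map $1-f^*$ has determinant $-1$, and hence is invertible, on both $H^2(S;\Z)$ and $\Pic S$.
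\item No curve in $S$ is periodic under $f$, since no zero of $P$ is a root of unity.
\item The Lefschetz number of $f$ is $3$, so $f$ has a fixed point. We choose one and call it $p$.
\item The Lefschetz numbers of the iterates of $f$ are unbounded, so $f$ has infinitely many periodic points \cite{SS74}.
\end{itemize}

\section{The threefold $X_0$}\label{susp}

From now on, $C\subset S-\{p\}$ is a smooth rational curve, a smooth elliptic curve, or the empty set. All three choices are available by Proposition \ref{surface}(2).

As $f^*-1$ is invertible on $\Pic S$, there are a line bundle $L$ and a holomorphic section $s$ of $f^*L\otimes L^{-1}$ with divisor $C$. Fix a Hermitian metric on $L$, and give the associated bundles the induced metrics. We rescale $s$ so that $|s|<1$ everywhere. Define
$$V=\{(\xi,\eta)\in f^*L\oplus L^{-1}\mid \xi\eta=s\},\qquad \Omega=\{(\xi,\eta)\in V\mid |\xi|\le1,\ |\eta|\le1\}.$$
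The threefold $V$ is smooth because $s$ vanishes transversally. The group $\C^*$ acts on it by $c\cdot(\xi,\eta)=(c\xi,c^{-1}\eta)$. The domain $\Omega$ is compact, and its boundary consists of the two disjoint hypersurfaces $\{|\xi|=1\}$ and $\{|\eta|=1\}$.

The open sets $\{\xi\ne0\}$ and $\{\eta\ne0\}$ of $V$ are the complements of the zero sections in $f^*L$ and $L^{-1}$, respectively. A non-zero vector $\xi\in(f^*L)_z=L_{f(z)}$ has an inverse $\eta=\xi^{-1}\in L^{-1}_{f(z)}$. This defines an equivariant biholomorphism
$$g\colon\{\xi\ne0\}\to\{\eta\ne0\}$$
covering $f$. It sends $\{|\xi|=1\}$ onto $\{|\eta|=1\}$, and $\{|\xi|>1\}$ onto $\{0<|\eta|<1\}$.

Gluing the two boundary components of $\Omega$ by $g$, we obtain a compact complex threefold $X_0$. The vector field that generates the action descends to $X_0$, so $\C^*$ acts on $X_0$. The fixed locus is $\{\xi=\eta=0\}$, which we identify with $C$. The unit circle $S^1$ acts freely on $X_0-C$.

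The fibre of $\Omega$ over $p$ is an annulus, and it closes up to an elliptic curve $E\subset X_0$. Take coordinates $z$ on $S$ centred at $p$. Trivialize $f^*L$ near $p$ and write $\xi=e^{2\pi iu}$. Then a neighbourhood of $E$ is the quotient of a neighbourhood of $\C\times\{0\}$ in $\C\times\C^2$ by the maps
\begin{equation}\label{deck}
\gamma_1(u,z)=(u+1,\,z),\qquad \gamma_2(u,z)=(u+\tau+h(z),\,f(z)).
\end{equation}
Here $h$ is holomorphic with $h(0)=0$, and $\operatorname{Im}\tau>0$ because $|e^{2\pi i\tau}|=|s(p)|<1$. The circle acts by real translations of $u$.

\begin{proposition}\label{orbit}
The orbit space $X_0/S^1$ is homeomorphic to the mapping torus of $f$. The curve $E$ maps onto the circle through $p$, and $C$ lies in one fibre. Over a small $2$-sphere linking $C$, the quotient map is the Hopf fibration.
\end{proposition}

\begin{proof}
The projection to $S$ and the function $(|\xi|^2-|\eta|^2)/(1-|s|^2)$ induce a homeomorphism $\Omega/S^1\to S\times[-1,1]$. It sends $C$ to $C\times\{0\}$, and $g$ identifies $(z,1)$ with $(f(z),-1)$. On a slice transverse to $C$, the circle acts on the coordinates $(\xi,\eta)$ with weights $1$ and $-1$. This gives the last assertion.
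\end{proof}

\begin{proposition}\label{measure}
There is a Borel probability measure on $X_0-E$ which is invariant under $e\in\C^*$ and has positive entropy.
\end{proposition}

\begin{proof}
By Cantat \cite{Ca01}, $f$ has an invariant probability measure $\mu$ of entropy $\log\lambda$ which is the product of two closed positive $(1,1)$-currents with continuous local potentials. By the Chern--Levine--Nirenberg inequality \cite[Chapter III, \S3]{De12}, plurisubharmonic functions are locally $\mu$-integrable. So the positive function $\rho=-\log|s|$ is $\mu$-integrable, and $\mu(C\cup\{p\})=0$.

Let $S'$ be the complement of all the iterates of $C\cup\{p\}$. It has full measure. Let $Y\subset X_0-E$ be the image of the part of $\Omega$ that lies over $S'$.

Consider the flow $r\mapsto e^r$. An orbit which enters $\Omega$ over $z\in S'$ has $|\xi|=|s(z)|$ at that moment. It leaves after time $\rho(z)$, and enters again over $f(z)$. So the induced flow on $Y/S^1$ is the special flow over $f$ with roof function $\rho$.

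By Abramov's formula \cite{Ab59}, the normalized suspension of $\mu$ has entropy $\log\lambda/\!\int\rho\,d\mu>0$ for the time-one map. We lift this measure to $Y$ using Haar measure on the circles. The lift is invariant, and its entropy is at least that of its factor.
\end{proof}

\section{The surgery lemma and the proof of the Main Theorem}\label{last}

We now replace $E$ by a surface. Let $\Delta\subset\C$ denote the open unit disc.

\begin{lemma}\label{key}
There is a compact complex threefold $X$ with a holomorphic $\C^*$-action and an invariant Hopf surface $H\subset X$ such that:
\begin{enumerate}
\item $X-H$ is equivariantly biholomorphic to $X_0-E$;
\item $H$ has a neighbourhood $S^1$-equivariantly homeomorphic to $S^1\times\Delta\times S^3$, with the circle acting on the first factor and with $H=S^1\times\{0\}\times S^3$;
\item a meridian of $H$ goes once around the base of the mapping torus $X_0/S^1$.
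\end{enumerate}
\end{lemma}

\begin{proof}
We first treat the linear part of \eqref{deck}, and then show that the other terms do not obstruct the construction.

\smallskip\noindent\emph{Step 1: the linear model.} Let $A$ be the derivative of $f$ at $p$, and put $\gamma_2^0(u,z)=(u+\tau,Az)$. Let $W_0$ be the quotient of $\C\times\C^2$ by $\gamma_1$ and $\gamma_2^0$, and let $E_0\subset W_0$ be the curve $z=0$. Choose a matrix $B$ with $e^{\tau B}=A$. Put
$$\kappa=2\pi i/\tau,\qquad c=\|B\|/\operatorname{Re}\kappa,$$
and note that $\operatorname{Re}\kappa>0$. Fix an integer $M>3c+3$, and define
$$v=e^{\kappa u},\qquad w=v^{-M}e^{-uB}z .$$
These functions are invariant under $\gamma_2^0$. They identify the quotient of $\C\times(\C^2-\{0\})$ by $\gamma_2^0$ with $\C^*\times(\C^2-\{0\})$. Translation of $u$ by $\theta\in\R$ becomes
\begin{equation}\label{flow}
(v,w)\mapsto\bigl(e^{\kappa\theta}v,\ e^{-\theta(B+M\kappa)}w\bigr),
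\end{equation}
and $\gamma_1$ is the case $\theta=1$.

Since $M>c$, the Hermitian part of $B+M\kappa$ is positive definite. So each orbit of \eqref{flow} in $\C\times(\C^2-\{0\})$ meets the set $|w|=1$ exactly once, and does so transversally. Therefore
$$W=\bigl(\C\times(\C^2-\{0\})\bigr)/\langle\gamma_1\rangle$$
is a complex manifold, equivariantly diffeomorphic to $S^1\times\C\times S^3$. The divisor $H=\{v=0\}$ is a Hopf surface, and $W-H=W_0-E_0$. Along a meridian of $H$, the coordinate $u$ increases by $\tau$.

Write $u=a+b\tau$ with $a,b$ real, so that $|v|=e^{a\operatorname{Re}\kappa}$. Every point of $W-H$ has a representative with $0\le b\le1$ and with $w$ in a fixed compact subset of $\C^2-\{0\}$. For such representatives there is a constant $K$ such that
\begin{equation}\label{est}
z=v^Me^{uB}w,\qquad \|e^{\pm uB}\|\le K\max(|v|,|v|^{-1})^{c}.
\end{equation}
Hence $z\to0$ if and only if $v\to0$. Thus the punctured neighbourhoods of $E_0$ in $W_0$ are exactly the punctured neighbourhoods of $H$ in $W$.

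\smallskip\noindent\emph{Step 2: comparison with $X_0$.} We have
$$\gamma_2\circ(\gamma_2^0)^{-1}(u,z)=(u+h_1(z),\ z+h_2(z)),$$
where $h_1=O(|z|)$ and $h_2=O(|z|^2)$ are holomorphic. Let $\beta\colon[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. For $0\le b\le1$ and small $z$, put
$$\Psi(u,z)=\bigl(u+\beta(b)h_1(z),\ z+\beta(b)h_2(z)\bigr).$$
This map commutes with real translations of $u$, and $\Psi\circ\gamma_2^0=\gamma_2\circ\Psi$ near $b=0$. It is the identity on $z=0$, and its derivative is invertible there. So it induces an $S^1$-equivariant diffeomorphism from a neighbourhood of $E_0$ in $W_0$ to a neighbourhood of $E$ in $X_0$.

Let $J$ be the pull-back by $\Psi$ of the complex structure of $X_0$. Since $\Psi$ is holomorphic in $z$, the $(0,1)$-vectors of $J$ are spanned by
$$\partial_{\bar z_1},\qquad\partial_{\bar z_2},\qquad \partial_{\bar u}+\nu_0\,\partial_u+\nu_1\,\partial_{z_1}+\nu_2\,\partial_{z_2}.$$
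Here $\nu=(\nu_0,\nu_1,\nu_2)$ solves the linear system
$$\nu_0\,\partial_u\Psi+\nu_1\,\partial_{z_1}\Psi+\nu_2\,\partial_{z_2}\Psi=-\partial_{\bar u}\Psi .$$
So $\nu$ is independent of $a$, smooth in $b$ and holomorphic in $z$, and it vanishes for $b$ near $0$ or $1$. The last two components of $\partial_u\Psi$ and $\partial_{\bar u}\Psi$ are $O(|z|^2)$, and the first component of $\partial_{\bar u}\Psi$ is $O(|z|)$. It follows that
$$\nu_0=O(|z|),\qquad \nu_1,\nu_2=O(|z|^2).$$

\smallskip\noindent\emph{Step 3: extension across $H$.} We rewrite these fields in the coordinates $(v,w)$, for $v$ small and $w$ in a compact set. The fields $\partial_{\bar z_j}$ span the same space as the fields $\partial_{\bar w_j}$. Modulo this space, $\partial_{\bar u}$ equals $\bar\kappa\bar v\,\partial_{\bar v}$.

The field $\partial_u$ has bounded coefficients, so by \eqref{est} the coefficients of $\nu_0\partial_u$ are $O(|v|^{M-c})$. The field $\nu_1\partial_{z_1}+\nu_2\partial_{z_2}$ has no $v$-component, and its $w$-component is
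$$v^{-M}e^{-uB}(\nu_1,\nu_2)=O\bigl(|v|^{-M-c+2(M-c)}\bigr)=O(|v|^{M-3c}).$$
Hence the $(0,1)$-vectors of $J$ are spanned by
$$\partial_{\bar w_1},\qquad\partial_{\bar w_2},\qquad\partial_{\bar v}+\Theta,$$
where $\Theta$ is a combination of $\partial_v,\partial_{w_1},\partial_{w_2}$ with coefficients $O(|v|^{M-3c-1})$.

These bounds persist when we apply $v\partial_v$, $\bar v\partial_{\bar v}$ or $\partial_{w_j}$ any number of times, because $b$ is a real affine function of $\log v$. So the derivatives of $\Theta$ of order $k$ are $O(|v|^{M-3c-1-k})$. By the choice of $M$, the field $\Theta$ extends by zero across $H$ as a field of class $C^2$.

Thus $J$ extends to an almost complex structure of class $C^2$ near $H$, which agrees along $H$ with that of $W$. Its Nijenhuis tensor vanishes off $H$, and so everywhere. By the Newlander--Nirenberg theorem, in the form valid for this regularity \cite{NW63}, $J$ is induced by a complex atlas.

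We glue this neighbourhood of $H$ to $X_0-E$ by $\Psi$. By Step 1, the result is a compact complex threefold $X$ that satisfies (2) and (3). The circle acts on $X$ by biholomorphisms. As $X$ is compact, this action complexifies to an action of $\C^*$, which extends the given one on $X_0-E$.
\end{proof}

\begin{proposition}\label{top}
The threefold $X$ is diffeomorphic to $S^6$ if $C$ is rational, to $S^3\times S^3$ if $C$ is elliptic, and to $S^1\times S^5$ if $C$ is empty.
\end{proposition}

\begin{proof}
By Proposition \ref{orbit} and Lemma \ref{key}, $Q=X/S^1$ is a closed topological $5$-manifold. It contains the $3$-sphere $\Sigma=H/S^1$, with a neighbourhood $\Delta\times\Sigma$. The complement $Q-\Sigma$ is the mapping torus of $f$ on $S-\{p\}$.

The space $S-\{p\}$ is simply connected. Its reduced homology is concentrated in degree $2$, where $1-f_*$ is invertible. So $\pi_1(Q-\Sigma)=\Z$, and the Wang sequence shows that $Q-\Sigma$ has the homology of a circle. By Lemma \ref{key}(3), a meridian of $\Sigma$ generates the fundamental group. Since $H_j(Q,Q-\Sigma)\cong H_{j-2}(S^3)$, it follows that $Q$ is a simply connected homology sphere.

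If $C$ is empty, the circle acts freely. Then $Q$ is a smooth homotopy $5$-sphere, and so it is diffeomorphic to $S^5$ \cite{Sm62, KM63}. The circle bundle $X\to S^5$ is trivial.

Suppose that $C$ is not empty. It is a connected surface of codimension three in $Q$, with a tubular neighbourhood. So $Q-C$ is simply connected, and
$$\pi_2(Q-C)\cong H_2(Q-C)\cong H_3(Q,Q-C)\cong\Z$$
is generated by a linking sphere. By Proposition \ref{orbit}, the circle bundle $X-C\to Q-C$ has Euler number $\pm1$ on this sphere. Its homotopy sequence shows that $X-C$ is $2$-connected. As $C$ has real codimension four in $X$, the manifold $X$ is $2$-connected too.

A closed $2$-connected $6$-manifold is diffeomorphic to $S^6$ or to a connected sum of copies of $S^3\times S^3$ \cite{Sm62, KM63}. The Euler characteristic of $X$ equals that of the fixed locus $C$, and this determines the number of copies.
\end{proof}

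The next lemma will be used to exclude meromorphic functions.

\begin{lemma}\label{inv}
The only $\C^*$-invariant irreducible compact surface in $X$ is $H$. On the other hand, $X-H$ contains infinitely many invariant irreducible compact curves.
\end{lemma}

\begin{proof}
By the Remmert--Stein theorem, any other invariant surface would give an invariant compact surface $G\subset X_0$. Every non-constant orbit in $X_0$ meets the hypersurface $|\xi|=1$. So the projection of $G\cap\{|\xi|=1\}$ to $S$ is a non-empty compact curve $\Gamma$.

Let $\Gamma_0$ be an irreducible component of $\Gamma$. Following the orbits forwards, we see that $f(\Gamma_0)\subset\Gamma$ unless $f(\Gamma_0)=C$. Following them backwards, we see that $f^{-1}(\Gamma_0)\subset\Gamma$ unless $\Gamma_0=C$.

Now $\Gamma$ has finitely many components, and no curve is periodic. So $f^k(\Gamma_0)=C=f^{-l}(\Gamma_0)$ for some $k\ge1$ and $l\ge0$. This makes $C$ a periodic curve, which is a contradiction.

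For the second assertion, take a periodic orbit of $f$ other than $\{p\}$. The fibres of $\Omega$ over it glue to an invariant compact curve in $X_0-E$. There are infinitely many periodic orbits, and they give disjoint curves.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Proposition \ref{top}, the three choices of $C$ give complex structures on the three manifolds. By Lemma \ref{key}(1), the measure of Proposition \ref{measure} is an invariant Borel probability measure on $X$. The variational principle then shows that the action has positive entropy.

Let $\psi$ be a meromorphic function on $X$, and let $Z$ be the holomorphic vector field that generates the action. In all three cases $H^2(X;\Z)=0$. So an irreducible compact curve is either contained in the polar divisor of $\psi$ or disjoint from it. In the second case $\psi$ is constant on the curve, and if the curve is invariant then $Z\psi$ vanishes on it.

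Suppose that $Z\psi$ is not identically zero. Then all the curves of Lemma \ref{inv} lie in the union of the poles of $\psi$ and the zeros of $Z\psi$. So infinitely many of them lie in one irreducible surface $G\ne H$. They also lie in the analytic set $\bigcap_{c\in\C^*}c\,G$, which must therefore be equal to $G$. Thus $G$ is invariant, contrary to Lemma \ref{inv}.

Hence $Z\psi=0$. If $\psi$ were not constant, its level sets would give infinitely many invariant surfaces, and this again contradicts Lemma \ref{inv}.
\end{proof}

\end{document}
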